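# Disorder destroys guided waves: asymptotic completeness for open random waveguides

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the full wave equation in an open waveguide whose guiding layer is a stationary random medium. Under a weak non-degeneracy condition we prove that, almost surely, every finite-energy wave radiates all of its energy out of the layer. The spectrum is purely absolutely continuous and the wave operators are unitary. This holds in every dimension and at every strength of disorder, with no forward-scattering approximation and no scaling limit. We prove the corresponding result for Schrödinger operators at positive energies. We also prove completeness for the Anderson surface model of Jakšić and Last in all dimensions and at all couplings.

## 1. Introduction

In the Pekeris model of a shallow ocean, guided modes carry energy along the water layer for ever [Wi]. Random fluctuations couple these modes to waves that radiate into the bottom. Does this drain *all* the guided energy?

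Two things could prevent it. Anderson localization could trap some energy, or the random layer could support non-radiating surface waves of its own. We show that neither happens.

### 1.1 Setting

Let $d\ge1$ and $\Omega=\mathbb R^d\times\Omega_\perp$, with coordinates $(x,y)$. The cross-section $\Omega_\perp$ is either $(0,\infty)$ with a Dirichlet condition at $0$ (the ocean), or $\mathbb R^n$ with $n\geq1$ (a slab or a fibre). For the half-line we put $n=1$. Write $\Sigma_R=\{|y|<R\}$ and fix $D>0$.

A *medium* is a real function $v\in L^\infty(\Omega)$ that vanishes outside $\Sigma_D$. We treat two models together:

- **acoustic:** $m=1+v$ and $q=0$, where we require $\operatorname{ess\,inf}m>0$;
- **Schrödinger:** $m=1$ and $q=-v$.

The operator
$$H=m^{-1}(-\Delta+q)$$
is self-adjoint on $\mathcal H=L^2(\Omega,m\,dx\,dy)$ with domain $H^2\cap H^1_0$. Let $H_0=-\Delta$. Let $J$ be a smooth real function of $|y|$ that equals $0$ for $|y|\le D$ and $1$ for $|y|\ge D+1$. The wave operators
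$$W_\pm=\operatorname*{s-lim}_{s\to\pm\infty}e^{isH}Je^{-isH_0}$$
exist for every medium. We call the medium **complete** if
$$\operatorname{Ran}W_+=\operatorname{Ran}W_-=\operatorname{Ran}1_{(0,\infty)}(H).$$
In the acoustic model this says that $W_\pm$ are unitary.

A *bump* is a bounded function $w\ge0$ with bounded support that vanishes outside $\Sigma_D$ and is positive a.e. on some ball.

A *stationary random medium* is a Borel probability measure on $L^2_{\rm loc}$ that is invariant under the horizontal translations $\tau_j$, $j\in\mathbb Z^d$, and is carried by media with $|v|\le M$ and $m\ge1/M$, for some constant $M$. Our non-degeneracy condition is the following.

> **(ND)** There is a bump $w$ such that every Borel set of probability one meets some line $\{v+tw:t\in\mathbb R\}$ in a set of positive Lebesgue measure.

### 1.2 Results

**Theorem 1.** *An ergodic stationary random medium satisfying* (ND) *is almost surely complete.*

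**Corollary 2.** *In the acoustic case of Theorem 1, the following hold almost surely.*

(a) *Every finite-energy solution of $m\,\partial_s^2p=\Delta p$ is asymptotic in energy norm, as $s\to+\infty$, to a solution of the free wave equation. For every $R$,*
$$\mathcal E_R(p,s):=\int_{\Sigma_R}\big(m|\partial_sp|^2+|\nabla p|^2\big)\longrightarrow0 .$$

(b) *Keep the random medium for $|x|\le L$, and replace it for $|x|>L$ by any fixed medium, such as the unperturbed waveguide. Let $p_L$ be the solution with fixed finite-energy initial data. Then*
$$\lim_{L\to\infty}\ \sup_R\ \limsup_{s\to\infty}\mathcal E_R(p_L,s)=0 .$$

**Example A.** Let $v=v_*+\sum_j\omega_j\tau_jw$. Here $v_*$ is any ergodic stationary medium, for instance the Pekeris profile or a layer with a rough bottom. The $\omega_j$ are bounded, i.i.d. and independent of $v_*$, and their law is not purely singular. In the acoustic case we assume that $m$ stays bounded below by a positive constant. This medium is ergodic, and (ND) follows from Fubini's theorem.

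**Example B.** Gomez [Go] takes $d=1$ and $m=n_1^2+\sqrt\epsilon\,V$ in the water. The field $V$ is centred Gaussian with covariance $\gamma_0(y,y')e^{-\alpha|x-x'|}$, where $\gamma_0$ is Lipschitz. On an infinite layer $m$ must be kept positive, so we clip $\sqrt\epsilon V$ at $\pm c$, with $0<c<n_1^2$. The medium is ergodic because the covariance decays.

Suppose that $\gamma_0(\cdot,y_0)$ is non-negative and non-zero for some $y_0$. For non-zero $0\le\chi\in C_c^\infty(\mathbb R)$, the bump $w=\chi(x)\gamma_0(y,y_0)$ lies in the Cameron–Martin space. Hence $V=V'+\zeta w$, with $\zeta$ a non-degenerate Gaussian independent of $V'$. With positive probability $\sqrt\epsilon\,|V|<c$ on $\operatorname{supp}w$, and there the medium is affine in $\zeta$. So (ND) holds for every $\epsilon>0$.

The absence of singular spectrum needs no stationarity and only one random parameter.

**Theorem 3.** *Let $v$ be any medium and $w$ any bump. For almost every $t$ for which $v+tw$ is a medium, the corresponding operator has purely absolutely continuous spectrum in $(0,\infty)$.*

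For the lattice model, let $H_0$ be the adjacency operator of $\mathbb Z^d\times\{0,1,\dots\}$, with spectrum $\sigma=[-2d-2,2d+2]$. Let $H=H_0+V(x)1_{\{y=0\}}$ and $W_\pm=\operatorname{s-lim}e^{isH}e^{-isH_0}$. These limits exist for every real $V$ [JL1].

**Theorem 4.** *Let $V$ be a stationary real random field on $\mathbb Z^d$. Suppose that the conditional law of $V(0)$ given $(V(x))_{x\ne0}$ is almost surely not a point mass. Then almost surely*
$$\operatorname{Ran}W_\pm=\mathcal H_{\rm ac}(H)\cap\operatorname{Ran}1_\sigma(H).$$
*This covers every non-constant i.i.d. potential, including Bernoulli potentials. If the $V(x)$ are i.i.d. with a density, then almost surely $\operatorname{Ran}W_\pm=\operatorname{Ran}1_\sigma(H)$.*

### 1.3 Previous results

**Random waveguides.** Coupled power equations with radiative loss go back to Marcuse [Ma] and Kohler–Papanicolaou [KP]. Gomez [Go] derived them for the two-dimensional Pekeris guide, including evanescent modes, and deduced exponential decay of the mean guided power. He discards backscattering, removes a small band of the transverse spectrum, and lets the disorder tend to zero. Later work on open guides, such as [BG], also uses the forward-scattering approximation and a weak-disorder limit.

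**Continuum surface models.** The wave operators exist, and the complement of their range consists of surface states [DS, BM]. For random surface potentials it is known that $[0,\infty)\subset\sigma_{\rm ac}$, and there are results on the spectral type at negative energies [HK, BSS]. For periodic layers the spectrum is purely absolutely continuous [FK], and surface states travel ballistically along the layer [BDKMY].

**Lattice surface models.** Jakšić and Last proved that the spectrum in $\sigma$ is purely absolutely continuous when the $V(x)$ are independent and have densities [JL1]. They excluded surface states in $\sigma$ for $d=1$ at sufficiently small or sufficiently large disorder [JL2]. Completeness is also known under suitable size conditions on $V$ [JL1], and for the explicitly solvable Maryland potential [JM, BBP].

Theorem 4 removes the restrictions of [JL2] on dimension and disorder. To my knowledge, neither completeness nor purity of the absolutely continuous spectrum was known for a continuum random layer that guides waves in the absence of disorder.

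Our results are qualitative. We do not obtain a rate of leakage at fixed disorder.

### 1.4 Method

The proof has three parts.

1. A stationary layer cannot capture waves sent in from outside (§3). This is a mass-transport argument in the spirit of [BLPS]. Traces per unit area were used in surface scattering in [SB].
2. At almost every energy, every source on the support of a bump can be detected from outside the layer, if one may vary the strength of the bump (§4).
3. If a guided wave existed, a small change of one bump would therefore couple it to the outside. The modified medium would then capture waves, contradicting the first part (§6).

We use three classical theorems.

**(T1) Unique continuation.** If $u\in H^2_{\rm loc}$ satisfies $|\Delta u|\le C|u|$ on a connected open set and vanishes on a ball, then $u=0$ [Hö, §17.2]. The proof uses an $L^2$ Carleman inequality, which can be summed over components. So the statement also holds for $\ell^2$-valued $u$.

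**(T2) Luzin–Privalov.** Let a function be analytic in a Jordan domain with rectifiable boundary. If it has non-tangential limit $0$ on a non-null subset of the boundary, it vanishes identically [Gol, Ch. X].

**(T3) Carleman's inequality.** If $S$ belongs to a Schatten class $\mathfrak S_p$ and has spectrum $\{0\}$, then $\|(1-\lambda S)^{-1}\|\le Ce^{C|\lambda|^p}$ [DuS, §XI.9].

## 2. Preliminaries

Write $z=E+i\eta$ and
$$R(z)=(H-z)^{-1},\qquad G(z)=R(z)m^{-1}=(-\Delta+q-zm)^{-1}.$$
Inner products are antilinear in the first argument, and $\langle\cdot,\cdot\rangle_m$ is that of $\mathcal H$. We also use the bilinear pairing $(f,g)=\int fg$, for which $G(z)$ is symmetric.

Put $a(z)=z$ in the acoustic model and $a(z)=1$ in the Schrödinger model. A subscript $t$ refers to the medium $v+tw$. The resolvent identity reads
$$G_t(z)-G(z)=t\,a(z)\,G(z)\,w\,G_t(z).\tag{2.1}$$

If $\chi$ is real and $\chi,\nabla\chi$ are bounded, then for $u\in D(H)$,
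$$\|\nabla(\chi u)\|^2=-\operatorname{Re}\int\chi^2\bar u\,\Delta u+\|u\nabla\chi\|^2\le C\big(\|1_{\operatorname{supp}\chi}u\|^2+\|1_{\operatorname{supp}\chi}Hu\|^2\big).\tag{2.2}$$

**Lemma 5.**

(a) *For bounded $Q\subset\Omega$ and $b\in\mathbb R$, we have $\|1_Q1_{(-\infty,b]}(H)\|_{\rm HS}\le C(Q,b,M)$.*

(b) *If $w$ is a bump and $wf(H)h=0$ for all bounded Borel $f$, then $h=0$.*

(c) *If $\eta>0$ and $\phi\in L^2$ has bounded support, then $e^{\delta|x|}G(z)\phi\in L^2$ for some $\delta>0$.*

*Proof.* (a) The operator $H$ is bounded on $\operatorname{Ran}1_{(-\infty,b]}(H)$. For $u$ in this subspace,
$$u=(1+H_0)^{-1}(u+mHu-qu).$$
The operator $(1+H_0)^{-1}$ maps $L^{p_1}$ to $L^{p_2}$ when $0\le1/p_1-1/p_2\le1/(d+n)$. After finitely many iterations, $1_{(-\infty,b]}(H)$ is bounded from $L^2$ to $L^\infty$. Its product with $1_Q$ is therefore Hilbert–Schmidt.

(b) We may assume that $h$ has bounded spectral support. For large $\beta$, the sequence $u_k=\beta^{-k}H^kh$ defines an element of $H^2(\Omega;\ell^2)$. It vanishes on a ball and satisfies $-\Delta u_k=\beta mu_{k+1}-qu_k$. Apply (T1).

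(c) This is the Combes–Thomas argument. For small $\alpha\in\mathbb C^d$, conjugation by $e^{\alpha\cdot x}$ is a small analytic perturbation of the invertible operator $-\Delta+q-zm:H^2\cap H_0^1\to L^2$. ∎

### Wave operators

Let $(\xi,k)$ be dual to $(x,y)$. Let $\mathcal D$ be the dense set of $\varphi$ whose Fourier transform lies in $C_c^\infty(\{k\ne0\})$, using odd extensions in the half-line case. Integration by parts in $k$ and Plancherel's theorem in $x$ give
$$\|e^{-is'H_0-is\sqrt{H_0}}\varphi\|_{H^1(\Sigma_R)}\le C_{\varphi,R}(1+|s|+|s'|)^{-2}\qquad(\varphi\in\mathcal D,\ ss'\ge0).\tag{2.3}$$

The first-order operator $\Theta=[-\Delta,J]$ is supported in $D\le|y|\le D+1$. It satisfies $HJ-JH_0=H_0J-JH=\Theta$. Hence $W_\pm$ exist, are isometric and intertwine $H_0$ with $H$. Moreover,
$$W_\pm\varphi=J\varphi+i\int_0^{\pm\infty}e^{isH}\Theta e^{-isH_0}\varphi\,ds\qquad(\varphi\in\mathcal D).\tag{2.4}$$
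Complex conjugation exchanges $W_+$ and $W_-$, so it suffices to study $W_+$.

Suppose that media converge in $L^2_{\rm loc}$ with a common bound $M$. By the resolvent identity, the operators $m^{1/2}Hm^{-1/2}$ converge in the strong resolvent sense. By (2.4), the $W_\pm$ converge strongly. In particular, the spectral projections of $H$ and the projections onto $\operatorname{Ran}W_\pm$ are Borel functions of the medium. All sets of media used below are therefore Borel.

The next lemma is Kato's smoothness argument [Ka].

**Lemma 6.** *Let $\Sigma=\Sigma_{D+2}$ and $f\in D(H)$. If*
$$\int_{\mathbb R}\big(\|1_\Sigma e^{-isH}f\|^2+\|1_\Sigma e^{-isH}Hf\|^2\big)\,ds<\infty,$$
*then $f\in\operatorname{Ran}W_+$.*

*Proof.* Suppose first that $\Omega_\perp\ne\mathbb R$. Let $\psi\in L^2(\Omega_\perp)$ be supported in $|y|\le D+2$. Its spectral density for $-\Delta_y$ at energy $k^2$ is at most $C\|\psi\|^2$, as we now check.

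- On the half-line the density is $(\pi k)^{-1}|\int\psi(y)\sin ky\,dy|^2$, and the bound is immediate.
- For $n\ge2$ it is $\frac12k^{n-2}\int_{S^{n-1}}|\hat\psi(k\theta)|^2d\theta$. For $k\le1$ use $\|\hat\psi\|_\infty\le C\|\psi\|$. For $k\geq 1$ use $k^{n-1}\int|\hat\psi(k\theta)|^2d\theta\le2\|\hat\psi\|\|\nabla\hat\psi\|$.

By Plancherel's theorem in time, it follows that $\int\|1_\Sigma e^{-isH_0}\varphi\|^2ds\le C\|\varphi\|^2$.

By (2.2) and the hypothesis, $\int\|\Theta e^{-isH}f\|^2ds<\infty$. Duhamel's formula and Cauchy–Schwarz now show that $e^{isH_0}Je^{-isH}f$ is Cauchy as $s\to\infty$. Call its limit $\varphi$. The function $(1-J)e^{-isH}f$ is square integrable and uniformly continuous in $s$, so it tends to zero. Hence $f=W_+\varphi$.

If $\Omega_\perp=\mathbb R$, run the same argument with a Dirichlet condition added to $H_0$ on $y=0$. Every solution of this decoupled equation is asymptotic to a free one. Indeed, the two operators in $y$ are purely absolutely continuous and their resolvents differ by rank one, so the Kato–Birman theorem applies. ∎

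## 3. Stationary media do not capture waves

A *probe of bandwidth $r$* is a real function
$$g(x,y)=b(x)\,e(|y|)\,S(y/|y|),$$
where $\hat b\in C_c^\infty(\{|\xi|<r\})$, $e\in C_c^\infty((D,D+1))$, and $S$ is a spherical harmonic. On the half-line $S=1$, and on the line $S$ is $1$ or the sign function.

For each rational $r>0$, fix a countable $L^2$-dense subset $\mathcal G_r$ of the probes of bandwidth $r$. Since $m=1$ on the support of a probe, $G(z)g=R(z)g$.

**Definition.** A medium is *non-capturing* if $1_{(r^2,\infty)}(H)g\in\operatorname{Ran}W_+$ for all rational $r>0$ and all $g\in\mathcal G_r$.

**Lemma 7.** *Let $g\in\mathcal G_r$ and let $I\subset(r^2,\infty)$ be a compact interval. For $E\in I$ and $u\in D(H)$,*
$$\sum_{j\in\mathbb Z^d}|(\tau_jg,u)|^2\le C\,\|u\|_{H^1}\,\|1_{\{|y|>D\}}(\Delta+E)u\|.\tag{3.1}$$
*For $f\in\operatorname{Ran}1_I(H)$,*
$$\sum_{j\in\mathbb Z^d}\int_{\mathbb R}|(\tau_jg,e^{-isH}f)|^2\,ds\le C\|f\|^2.\tag{3.2}$$
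*The constants depend only on $g$, $I$ and $M$.*

*Proof.* Let $\hat u$ be the Fourier transform in $x$. For $\rho>D$, set
$$U(\xi,\rho)=\rho^{(n-1)/2}\int\hat u(\xi,\rho\theta)S(\theta)\,d\theta.$$
Define $F$ in the same way from $(\Delta+E)u$. For $|\xi|<r$,
$$U''+(\lambda-\kappa\rho^{-2})U=F,\qquad\lambda=E-|\xi|^2\ge\min I-r^2>0,$$
where $\kappa$ depends only on $S$ and $n$.

For a.e. $\xi$, the function $\mathcal Q=|U'|^2+\lambda|U|^2$ is integrable in $\rho$ and satisfies
$$|\mathcal Q'|\le2|U'||F|+C\rho^{-2}\mathcal Q.$$
Gronwall's inequality, started from infinity, gives $\sup_\rho|U|^2\le C\int_D^\infty|U'||F|\,d\rho$.

The numbers $(\tau_jg,u)$ have the form $\int e^{ij\cdot\xi}\Psi(\xi)\,d\xi$, where $\Psi$ is supported in $|\xi|<r$ and $|\Psi|\le C\sup_\rho|U|$. Bessel's inequality bounds the sum of their squared moduli by $C_r\int|\Psi|^2$. Cauchy–Schwarz then gives (3.1). Bessel's inequality also shows that $\Gamma u=((\tau_jg,u))_j$ is bounded from $\mathcal H$ to $\ell^2$.

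For (3.2), put
$$u_E=\operatorname{Im}R(E+i\eta)f=\frac12\int_{\mathbb R} e^{iEs-\eta|s|}e^{-isH}f\,ds.$$
Then $\|u_E\|_{H^1}\le C\|u_E\|$, and the spectral theorem gives
$$\int\|u_E\|_m^2\,dE=\frac{\pi}{2\eta}\|f\|_m^2,\qquad\int\|(H-E)u_E\|_m^2\,dE=\frac{\pi\eta}2\|f\|_m^2 .$$
Apply (3.1) on a compact neighbourhood $I'\subset(r^2,\infty)$ of $I$. This gives $\int_{I'}\|\Gamma u_E\|^2dE\le C\|f\|^2$. The integral over $\mathbb R\setminus I'$ is $O(\eta^2)$. Use Plancherel's theorem in $s$ and let $\eta\to0$. ∎

**Proposition 8.** *Every stationary random medium is almost surely non-capturing.*

*Proof.* Take $g$ and $I$ as in Lemma 7, and let $F(\lambda)$ be $1_I(\lambda)$ or $\lambda1_I(\lambda)$. The translates of $Q=[0,1)^d\times\{|y|<D+2\}$ tile $\Sigma$. By stationarity, we may translate the probe instead of the cell:
$$\mathbb E\int\|1_\Sigma e^{-isH}F(H)g\|_m^2\,ds=\mathbb E\sum_j\int\|1_Qe^{-isH}F(H)\tau_jg\|_m^2\,ds .$$
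Let $(e_l)$ be an orthonormal basis of $\mathcal H$. By (3.2), the expression under the expectation on the right is
$$\sum_l\sum_j\int|(\tau_jg,e^{isH}F(H)1_Qe_l)|^2\,ds\le C\|F(H)1_Q\|^2_{\rm HS}.$$
By Lemma 5(a), this is bounded by a deterministic constant. Lemma 6 gives $1_I(H)g\in\operatorname{Ran}W_+$ almost surely. Countably many pairs $(g,I)$ suffice. ∎

## 4. Every local source can be observed from outside

This section is deterministic. Fix a medium and a bump $w$. On $\mathcal K=L^2(\{w>0\})$ define
$$A(z)=w^{1/2}G(z)w^{1/2},\qquad p_f(z)=w^{1/2}R(z)f\quad(f\in\mathcal H).$$
For $\eta>0$ we have $\operatorname{Im}A(z)\ge0$. An argument $E$ will denote the boundary value from the upper half-plane.

**Lemma 9.** *There is a factorization $A(z)=Y^*(1+K(z))Y$, where $Y\in\mathfrak S_p$ for $p>d+n$ and $K(z)$ is compact. The functions $K(z)$ and $p_f(z)$ have non-tangential norm limits at almost every $E$, from either half-plane. For almost every $E$, the operator $A(E)$ is injective.*

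*Proof.* We first recall that if $Z$ is Hilbert–Schmidt, then $T(z)=Z^*R(z)Z$ has non-tangential norm limits a.e. (de Branges, Birman–Entina; see [Ya, §6.1]). Indeed, for $\eta>0$, the function $\delta(z)=\det(1-iT(z))$ satisfies
$$|\delta|^2=\det(1+2\operatorname{Im}T+T^*T)\ge1+\|T\|^2_{\rm HS}.$$
So $1/\delta$ and $T/\delta$ are bounded analytic functions with values in Hilbert spaces. Both have non-tangential limits a.e., and the limit of $1/\delta$ is non-zero a.e. Taking adjoints handles the lower half-plane.

Now split $R=R\,1_{(-\infty,b]}(H)+R\,1_{(b,\infty)}(H)$. The second term is analytic across $(-\infty,b)$. By Lemma 5(a), the limits of $1_\Lambda G(z)1_\Lambda$ exist a.e. for every bounded $\Lambda$. Adjoining the vector $f$ to $Z$ gives the limits of $p_f$.

Choose $c$ with $H+c\ge1$, and put $Y=(H+c)^{-1/2}m^{-1}w^{1/2}$. Its adjoint $Y^*=w^{1/2}(H+c)^{-1/2}$ factors through the restriction of $H_0^1$ to a bounded set. Hence $Y\in\mathfrak S_p$ for $p>d+n$. Let $\Pi$ be the orthogonal projection onto $\overline{\operatorname{Ran}Y}$. The factorization holds with
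$$K(z)=(z+c)\,\Pi R(z)\Pi .$$

Take a real $\chi\in C_c^\infty(\mathbb R^{d+n})$ equal to $1$ on $\operatorname{supp}w$. The bounded operator $X=(H+c)^{1/2}\chi(H+c)^{-1/2}$ satisfies $Y^*X=Y^*$, so $\Pi X=\Pi$. By (2.2) and Lemma 5(a), $X1_{(-\infty,b]}(H)$ is Hilbert–Schmidt. Hence so is $\Pi1_{(-\infty,b]}(H)$. The splitting above, with $b$ arbitrarily large, shows that $K(z)$ is compact and has the required limits.

Finally, take a bounded open set $\Lambda\subset\Omega$ containing $\{w>0\}$, and an $E$ at which $1_\Lambda G1_\Lambda$ has a limit. For $\phi\in\mathcal K$, the function $u=\lim1_\Lambda G(z)w^{1/2}\phi$ solves
$$(-\Delta+q-Em)u=w^{1/2}\phi\quad\text{in }\Lambda.$$
Thus $u\in H^2_{\rm loc}(\Lambda)$. If $A(E)\phi=0$, then $u=0$ a.e. on $\{w>0\}$. The derivatives of a Sobolev function vanish a.e. on its zero set, so the equation gives $\phi=0$. ∎

**Proposition 10.** *Fix a rational $r>0$. For almost every $E$, the subspace*
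$$\mathcal N(E)=\{\phi\in\mathcal K:\ (p_g(E),A(E)^k\phi)=0\ \text{ for all }g\in\mathcal G_r,\ k\ge0\}$$
*is $\{0\}$.*

*Proof.* Call $\phi\ne0$ a *hidden eigenvector* at $z$ if $A(z)\phi=\mu\phi$ with $\mu\ne0$, and $(p_g(z),\phi)=0$ for all $g\in\mathcal G_r$.

**Step 1. There are no hidden eigenvectors when $\eta>0$.**

Suppose $\phi$ is one, and let $u=G(z)w^{1/2}\phi$. Then $(g,u)=(p_g(z),\phi)=0$ for all $g\in\mathcal G_r$. Hence $\hat u(\xi,y)=0$ for $|\xi|<r$ and $D<|y|<D+1$.

By Lemma 5(c), $\hat u$ is real-analytic in $\xi$. So $u$ vanishes on the whole shell $D<|y|<D+1$. (Analyticity in $\xi$ is used similarly in [We].) Since $(-\Delta+q-zm)u=\mu^{-1}wu$, (T1) gives $u=0$. Then $\phi=0$, a contradiction.

**Step 2. There are no hidden eigenvectors at almost every real $E$.**

Let $\mathcal Z$ be the set of $E$ at which $A$ and all the $p_g$ have non-tangential limits and a hidden eigenvector exists. Suppose that $\mathcal Z$ is not null. For each $E\in\mathcal Z$, choose:

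- a circle $\gamma$ in the resolvent set of $A(E)$, with the hidden eigenvalue inside and $0$ outside;
- a neighbourhood $\mathcal U$ of $A(E)$ in the compact operators, on which the Riesz projections for $\gamma$ are defined and differ pairwise by less than $1$ in norm;
- a number $\delta>0$ such that $A(z)\in\mathcal U$ whenever $|\operatorname{Re}z-E|<\operatorname{Im}z<\delta$.

The space of compact operators is separable, so these choices can be made from a countable family. After shrinking $\mathcal Z$ to a non-null subset, we may assume that $\gamma,\mathcal U,\delta$ do not depend on $E$ and that $\operatorname{diam}\mathcal Z<\delta$. Then $A(z)\in\mathcal U$ throughout
$$O=\{z:\operatorname{dist}(\operatorname{Re}z,\mathcal Z)<\operatorname{Im}z<\delta\}.$$
This is a Jordan domain with rectifiable boundary, and $\mathcal Z\subset\partial O$.

For $z\in O\cup\mathcal Z$, let $P(z)$ be the Riesz projection of $A(z)$ for $\gamma$. Fix $z_0\in O$ and a basis $e_1,\dots,e_\nu$ of $\operatorname{Ran}P(z_0)$. Then the vectors $P(z)e_i$ form a basis of $\operatorname{Ran}P(z)$.

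Consider the matrix with rows indexed by $(g,k)$, columns indexed by $i$, and entries
$$(p_g(z),A(z)^kP(z)e_i).$$
Its kernel corresponds to the largest $A(z)$-invariant subspace of $\operatorname{Ran}P(z)$ that all the $p_g(z)$ annihilate. So the kernel is non-zero exactly when there is a hidden eigenvector with eigenvalue inside $\gamma$.

By Step 1, some $\nu\times\nu$ minor is non-zero at $z_0$. This minor is analytic in $O$. It has non-tangential limit $0$ at every point of $\mathcal Z$, because a non-tangential approach in $O$ is also non-tangential in the half-plane. This contradicts (T2).

**Step 3. Conclusion.**

We adapt Keldysh's completeness argument [GK, Ch. V]. Fix an $E$ for which Step 2 and Lemma 9 hold, and suppose that $\mathcal N=\mathcal N(E)\ne\{0\}$. This subspace is closed and invariant under $A=A(E)$. By Step 2, the compact operator $A|_{\mathcal N}$ has spectrum $\{0\}$.

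Let $B$ be the compression of $1+K(E)$ to $\overline{Y\mathcal N}$. Since $\operatorname{Im}A\ge0$, we have $\operatorname{Im}B\ge0$, and therefore $\ker B=\ker B^*$. So $\mathcal L=\overline{Y\mathcal N}\ominus\ker B$ reduces $B$. The restriction $B_1=B|_{\mathcal L}$ is injective and differs from the identity by a compact operator. It is thus invertible, with $B_1^{-1}=1+K_1$ and $K_1$ compact.

Let $Y_1:\mathcal N\to\mathcal L$ be $Y$ followed by the orthogonal projection onto $\mathcal L$. Then
$$A|_{\mathcal N}=Y_1^*B_1Y_1.$$
Since $A$ is injective, $\mathcal L\ne\{0\}$. The operator $T=Y_1Y_1^*\in\mathfrak S_p$ is non-negative, and it is injective because $Y_1$ has dense range.

The operators $B_1T$ and $A|_{\mathcal N}$ have the same non-zero spectrum, which is empty. By (T3),
$$F(\lambda)=(B_1^{-1}-\lambda T)^{-1}=(1-\lambda B_1T)^{-1}B_1$$
is entire of finite order.

On any ray from the origin other than the positive real axis, $(1-\lambda T)^{-1}$ is bounded and tends strongly to $0$. Hence $\|(1-\lambda T)^{-1}K_1\|\to0$. For large $|\lambda|$ on the ray,
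$$F(\lambda)=\big(1+(1-\lambda T)^{-1}K_1\big)^{-1}(1-\lambda T)^{-1}.$$
So $F$ is bounded on the ray and tends strongly to $0$ along it.

Apply the Phragmén–Lindelöf theorem in finitely many narrow sectors bounded by such rays. It shows that $F$ is bounded, hence constant, hence zero. But $F(0)=B_1\ne0$. ∎

## 5. Proof of Theorem 3

**For almost every $E>0$, $A(E)$ has no non-zero real eigenvalue.** Suppose that $A(E)\phi=\mu\phi$ with $\mu$ real. Put $u=G(E+i\eta)w^{1/2}\phi$. As $\eta\to0$,
$$\eta\|u\|_m^2=\operatorname{Im}\langle\phi,A(E+i\eta)\phi\rangle\longrightarrow0 .$$
For $|y|>D$ we have $(\Delta+E)u=-i\eta u$. Also $\|u\|_{H^1}\le C(\|u\|+\|\phi\|)$. If $r^2<E$ and $g\in\mathcal G_r$, then (3.1) gives
$$|(p_g(E+i\eta),\phi)|^2=|(g,u)|^2\le C\eta\|u\|(\|u\|+\|\phi\|)\longrightarrow0 .$$
So $\phi\in\mathcal N(E)$, and $\phi=0$ by Proposition 10.

Consequently there is a null Borel set $\mathcal Z_0\subset(0,\infty)$ such that $1-ta(E)A(E)$ is invertible for *all* real $t$ and all positive $E\notin\mathcal Z_0$. By (2.1), the boundary value
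$$A_t(E)=(1-ta(E)A(E))^{-1}A(E)$$
exists at these energies.

For $\phi\in\mathcal K$, let $\mu_t$ be the spectral measure of $H_t$ for the vector $m_t^{-1}w^{1/2}\phi$. Its Borel transform is $\langle\phi,A_t(z)\phi\rangle$. Hence the singular part of $\mu_t$ in $(0,\infty)$ is carried by $\mathcal Z_0$.

**Spectral averaging** (compare [SW]). By moving the base point along the line, it suffices to treat $t\in[t_1,t_2]\subset(0,\infty)$. Fix $z$ with $E,\eta>0$. For $\operatorname{Im}\zeta\ge0$, put
$$u_\zeta=(-\Delta+q-zm-\zeta w)^{-1}w^{1/2}\phi,\qquad\Phi(\zeta)=\langle\phi,w^{1/2}u_\zeta\rangle .$$
Then
$$\operatorname{Im}\Phi=\eta\|u_\zeta\|_m^2+\operatorname{Im}\zeta\,\|w^{1/2}u_\zeta\|^2.$$
It follows that $\Phi$ is bounded for fixed $\eta$, that $\operatorname{Im}\Phi\ge0$, and that $|\Phi(\zeta)|\le\|\phi\|^2/\operatorname{Im}\zeta$.

The function $t\mapsto\operatorname{Im}\Phi(ta(z))$ is therefore bounded, non-negative and harmonic in the quadrant $0<\arg t<\pi/2$, and it is continuous up to the boundary. Poisson's formula at $t=e^{i\pi/4}$ gives
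$$\int_{t_1}^{t_2}\operatorname{Im}\langle\phi,A_t(z)\phi\rangle\,dt\le C\operatorname{Im}\Phi(e^{i\pi/4}a(z))\le\frac{C\|\phi\|^2}{\min(1,E)},$$
uniformly in $\eta$. So $\int_{t_1}^{t_2}\mu_t\,dt$ is absolutely continuous on $(0,\infty)$, and $\mu_t(\mathcal Z_0)=0$ for almost every $t$.

Apply this to a countable dense set of $\phi$. For almost every $t$, the projection $P_{\rm s}$ onto the singular subspace of $H_t$ in $(0,\infty)$ satisfies $w^{1/2}P_{\rm s}=0$. By Lemma 5(b), $P_{\rm s}=0$. ∎

## 6. Absence of absolutely continuous guided waves

Let $h\in\mathcal H_{\rm ac}(H)$ be orthogonal to $\operatorname{Ran}W_+$. By Lemma 9, the limit
$$\psi_h(E)=\lim_{\eta\downarrow0}w^{1/2}\operatorname{Im}R(E+i\eta)h$$
exists in $\mathcal K$ for almost every $E$. The function $\psi_h/\pi$ is the density of the vector measure $S\mapsto w^{1/2}1_S(H)h$.

**Lemma 11.** *Suppose that $v$ and $v+tw$ are both non-capturing, where $t\ne0$. For $g\in\mathcal G_r$, put $p_{g,t}(z)=w^{1/2}R_t(z)g$. Then*
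$$\langle\psi_h(E),p_{g,t}(E)\rangle=0\qquad\text{for almost every }E>r^2 .$$

*Proof.* Apply (2.1) to $g$ and pair with $\eta R(z)h$ in $\mathcal H$. Since $\eta R^*R=\operatorname{Im}R$, we obtain
$$ta(z)\,\langle w^{1/2}\operatorname{Im}R(z)h,\,p_{g,t}(z)\rangle=\eta\langle R(z)h,R_t(z)g\rangle_m-\eta\langle R(z)h,R(z)g\rangle_m .\tag{6.1}$$
As $\eta\downarrow0$, the left side converges a.e. to $ta(E)\langle\psi_h(E),p_{g,t}(E)\rangle$.

Since $h$ is absolutely continuous, $\eta\|R(E+i\eta)h\|_m^2$ converges in $L^1(dE)$. The functions $\eta\|R_t(z)g\|^2$ and $\eta\|R(z)g\|^2$ are bounded in $L^1(dE)$. By Cauchy–Schwarz, the right side of (6.1) is uniformly integrable.

By Vitali's theorem, it therefore suffices to show that the integral of the right side over $I$ tends to $0$. Here $I\subset(r^2,\infty)$ is any compact interval whose endpoints are not eigenvalues of $H$ or $H_t$.

For such an $I$ and any $f$, the spectral theorem and dominated convergence give
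$$\int_I\eta\|R(z)1_{I^c}(H)f\|^2dE+\int_{I^c}\eta\|R(z)1_I(H)f\|^2dE\longrightarrow0 .$$
The same holds for $H_t$. Put $h_I=1_I(H)h$ and $g_I=1_I(H_t)g$. By Plancherel's theorem,
$$\int_I\eta\langle R(z)h,R_t(z)g\rangle_m\,dE=2\pi\eta\int_0^\infty e^{-2\eta s}\langle e^{-isH}h_I,e^{-isH_t}g_I\rangle_m\,ds+o(1).\tag{6.2}$$

Because $v+tw$ is non-capturing, $e^{-isH_t}g_I-Je^{-isH_0}\varphi\to0$ for some $\varphi$. As $s\to\infty$, the inner product in (6.2) therefore tends to $\langle h_I,W_+\varphi\rangle_m$. This is zero, because $\operatorname{Ran}W_+$ reduces $H$ and is orthogonal to $h$. So (6.2) tends to $0$.

The second term in (6.1) is treated in the same way, using that $v$ is non-capturing. ∎

**Proposition 12.** *Suppose that $v$ and all $v+t_lw$ are non-capturing, where $0\ne t_l\to0$. Then, for the medium $v$,*
$$\operatorname{Ran}W_\pm=\mathcal H_{\rm ac}(H)\cap\operatorname{Ran}1_{(0,\infty)}(H).$$

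*Proof.* The inclusion $\subset$ follows from the intertwining property. For the converse, take $h$ as above. By (2.1), for almost every $E$ and all large $l$,
$$p_{g,t_l}(E)=(1-t_la(E)A(E))^{-1}p_g(E).$$
For almost every $E>r^2$ and every $g\in\mathcal G_r$, consider the function
$$t\mapsto\langle\psi_h(E),(1-ta(E)A(E))^{-1}p_g(E)\rangle.$$
It is analytic near $0$, and by Lemma 11 it vanishes at $t_l$ for large $l$. All its Taylor coefficients therefore vanish:
$$\langle\psi_h(E),A(E)^kp_g(E)\rangle=0\qquad(k\ge0).$$
Since $A(E)$ is symmetric for the bilinear pairing, $\overline{\psi_h(E)}\in\mathcal N(E)$. Proposition 10 gives $\psi_h(E)=0$.

As $r$ is arbitrary, this holds for almost every $E>0$. Thus $wf(H)1_{(0,\infty)}(H)h=0$ for all bounded Borel $f$. Lemma 5(b) gives $1_{(0,\infty)}(H)h=0$. ∎

## 7. Proofs of Theorem 1 and Corollary 2

**Proof of Theorem 1.** Let $\mathcal B$ be the Borel set of media with bound $M$ that are non-capturing but not complete.

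Consider a line $v+\mathbb Rw$, and let $\mathcal T$ be the set of $t$ for which $v+tw$ is a non-capturing medium. Only countably many points of $\mathcal T$ are isolated, and Proposition 12 applies at all the others. Together with Theorem 3, this shows that $v+tw$ is complete for almost every $t\in\mathcal T$.

So $\mathcal B$ meets every line in a null set. By (ND), $\mathbb P(\mathcal B)<1$. By Proposition 8, the medium is therefore complete with positive probability. Completeness is invariant under translations, so by ergodicity it has probability one. ∎

**Proof of Corollary 2.** In any acoustic medium, and for $\varphi_1,\varphi_2\in\mathcal D$, put
$$p=e^{-is\sqrt H}W_+\varphi_1+e^{is\sqrt H}W_-\varphi_2,\qquad p_0=e^{-is\sqrt{H_0}}\varphi_1+e^{is\sqrt{H_0}}\varphi_2 .\tag{7.1}$$
These two solutions have the same energy. By (2.3) and (2.4), for $\varphi\in\mathcal D$,
$$\|(W_\pm-J)e^{\mp is\sqrt{H_0}}\varphi\|\to0\qquad(s\to+\infty).$$
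Apply this to $\varphi_i$, $\sqrt{H_0}\varphi_i$ and $H_0\varphi_i$, and note that $\Theta p_0\to0$ by (2.3). We find that $p-Jp_0$, $\partial_s(p-Jp_0)$ and $H(p-Jp_0)$ all tend to $0$ in $L^2$. Using (2.3) again, $p-p_0\to0$ in energy norm and $\mathcal E_R(p,s)\to0$.

If the medium is complete, the solutions $p$ in (7.1) are dense among all finite-energy solutions. Conservation of energy then gives (a).

For (b), by density and conservation of energy we may take the initial data of a solution $p$ as in (7.1). Define $\tilde p_L$ by (7.1) in the truncated medium, with the same $\varphi_i$.

By §2, $W_\pm^L\to W_\pm$ strongly. Since $-\Delta W^L_\pm\varphi=m_LW^L_\pm H_0\varphi$, the initial data of $\tilde p_L$ converge to those of $p$ in energy norm. So the conserved energy of $p_L-\tilde p_L$ tends to $0$ as $L\to\infty$. The first paragraph of the proof did not use completeness, so $\mathcal E_R(\tilde p_L,s)\to0$ for each $L$ and $R$. This proves (b). ∎

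## 8. Proof of Theorem 4

Cover the interior of $\sigma$ by countably many compact intervals $I$ with the following property. There are $\delta>0$ and a non-empty open set $O\subset\mathbb T^d$ such that
$$\lambda=E-2\sum_{i=1}^d\cos\xi_i\quad\text{satisfies}\quad|\lambda|\le2-\delta\qquad(E\in I,\ \xi\in O).$$
Fix such an $I$. As a probe, take $g(x,y)=b(x)1_{\{y=0\}}$ with $\hat b=1_O$. Note that $b(0)\ne0$.

**The flux inequality.** For $u\in D(H)$ and $\xi\in O$, put $U(y)=\hat u(\xi,y)$. For $y\ge1$, the Fourier transform of $(H-E)u$ is
$$F(y)=U(y+1)+U(y-1)-\lambda U(y).$$
The quantity
$$\mathcal Q(y)=|U(y)|^2+|U(y+1)|^2-\lambda\operatorname{Re}\big(U(y)\overline{U(y+1)}\big)$$
is at least $\frac\delta2|U(y)|^2$ and tends to $0$ as $y\to\infty$. It satisfies
$$\mathcal Q(y)-\mathcal Q(y-1)=\operatorname{Re}\Big[\big(\overline{U(y+1)}-\overline{U(y-1)}\big)F(y)\Big].$$
Summing in $y$ and integrating over $O$ gives
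$$\sum_j|\langle\tau_jg,u\rangle|^2\le C\|u\|\,\|(H-E)u\|.$$
This holds for $E$ in a neighbourhood of $I$, with $C$ independent of $V$.

**No capture.** The proofs of (3.2) and Proposition 8 now apply with $Q=\{(0,0),(0,1)\}$. They give, almost surely,
$$\int\|1_{\{y\le1\}}e^{-isH}1_I(H)g\|^2ds<\infty .$$
With $J=1_{\{y\ge1\}}$, the operator $H_0J-JH$ is bounded and involves only the rows $y\le1$. On these rows the free transverse spectral density, $\sin^2((y+1)k)/(\pi\sin k)$, is bounded. The proof of Lemma 6 therefore gives, almost surely,
$$1_I(H)g\in\operatorname{Ran}W_+.\tag{8.1}$$

**Changing one site.** Condition on $(V(x))_{x\ne0}$. The conditional law of $V(0)$ is not a point mass, and it is carried by values for which (8.1) holds. So for almost every $V$ there is a $t\ne0$ such that (8.1) holds for both $V$ and $V+t\delta_0$.

Let $h\in\mathcal H_{\rm ac}(H)\cap\operatorname{Ran}1_\sigma(H)$ be orthogonal to $\operatorname{Ran}W_+$. Let $\delta_o$ be the unit vector at $(0,0)$. The proof of Lemma 11 gives
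$$\overline{\langle\delta_o,\operatorname{Im}R(E+i0)h\rangle}\;\langle\delta_o,R_t(E+i0)g\rangle=0\qquad\text{for almost every }E\in I .$$
The second factor is the boundary value of the Borel transform of a complex measure of total mass $b(0)\ne0$. By the Luzin–Privalov theorem it is non-zero almost everywhere. So the first factor vanishes almost everywhere on $I$.

Using all the intervals $I$, we conclude that $f(H)h$ vanishes at $(0,0)$ for every bounded Borel $f$. This holds almost surely, simultaneously for all such $h$. By stationarity it holds at every boundary site.

If $u$ and $Hu$ both vanish on the rows $0,\dots,y$, then $u$ vanishes on row $y+1$. Since $h$ has bounded spectral support, induction on $y$ gives $h=0$. This proves the first assertion.

For i.i.d. potentials with a density, $H$ almost surely has no singular spectrum in $\sigma$ [JL1]. This gives the last assertion. ∎
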